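# Classification of the entire solutions of the one-phase problem in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all classical solutions of the one-phase Bernoulli problem in $\mathbb R^2$, with no assumption on topology, symmetry or Morse index. A connected positive phase is a half-plane, the exterior of a disk, the double hairpin, or a Baker–Saffman–Sheffield domain. One step of the proof holds in every dimension: an entire solution that is asymptotic to a wedge has a hyperplane of symmetry.

## 1. Introduction

A *classical solution* in $\mathbb R^n$ is a continuous function $u\ge0$ such that $\Omega=\{u>0\}$ is a smooth open set with nonempty boundary, $u\in C^\infty(\overline\Omega)$, and
$$\Delta u=0\ \text{ in }\Omega,\qquad |\nabla u|=1\ \text{ on }\partial\Omega .$$
The set $\Omega$ determines $u$, by uniqueness for the Cauchy problem. Hauswirth, Hélein and Pacard [HHP] called such domains *exceptional*, found the double hairpin, and raised the problem of classifying them.

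The best previous results in the plane are these.

- Khavinson, Lundberg and Teodorescu [KLT] treated exteriors of bounded domains and simply connected Smirnov domains.
- Traizet [Tr] treated all domains of finite connectivity. Using the theorem of Meeks and Wolf [MW], he also treated periodic domains whose quotient has finite connectivity. See also [EL].
- Basulto and Kamburov [BK1] treated solutions of finite Morse index.

Whether the known examples are the only planar solutions is stated as an open problem in [BK2]. We prove that they are.

**Theorem 1.** *Let $u$ be a classical solution in $\mathbb R^2$. If $\Omega$ is connected, then up to a similarity it is one of the following:*

1. *a half-plane;*
2. *the exterior of a disk;*
3. *the double hairpin $\{|x|<\frac\pi2+\cosh y\}$;*
4. *for some $\beta\in(0,1)$, the complement of the union of the translates of*
$$K_\beta=\{\beta\cosh y\le\cos\beta x,\ |x|<\pi/(2\beta)\}$$
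*by the integer multiples of $(\pi+\pi/\beta,\,0)$.*

*If $\Omega$ is disconnected, it is the complement of a strip.*

The domains in (4) are the hollow vortex rows of Baker, Saffman and Sheffield [BSS]. Their slope at infinity is $\sqrt{(1-\beta)/(1+\beta)}$.

We say that $u$ is *asymptotic to a wedge* if every sequence $R_k\to\infty$ has a subsequence along which
$$u(R_kx)/N_k\longrightarrow|x\cdot e|\quad\text{locally uniformly}$$
for some numbers $N_k>0$ and some unit vector $e$. This holds, for example, if every blow-down of $u$ has the form $s|x\cdot e|$ with $s>0$. Both $s$ and $e$ may depend on the sequence, and no rate is assumed.

**Theorem 2.** *Let $n\ge2$, and let $u$ be a classical solution in $\mathbb R^n$ that is asymptotic to a wedge. After a rigid motion, $u(x',-x_n)=u(x',x_n)$, and $u$ is nondecreasing in $x_n$ for $x_n\ge0$.*

Symmetry was previously proved for such solutions when they have finite index in low dimensions [FFS], or when the positive phase has two ends [LWWY]. Those results also give axial symmetry. Theorem 2 allows infinitely many necks or holes, of arbitrary sizes.

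**Relation to minimal surfaces.** Bi [Bi] recently proved that a connected, properly embedded minimal surface in $\mathbb R^3$ of density two at infinity is a catenoid or a Scherk surface. Theorem 1 is the free boundary counterpart of that result. Traizet's correspondence between the two problems is established in [Tr] under a non-thinning hypothesis on the zero set. To apply [Bi] one would also need properness and the value of the density. Our proof is direct and uses neither the theorem of [Bi] nor that of [MW].

The main new arguments are in Sections 2 and 4. Section 2 combines moving spheres (cf. [Se], [LZ]) with a compactness scheme modelled on improvement of flatness (cf. [DS]). Section 4 obtains periodicity from a maximum principle for a pair of bounded harmonic functions. Section 3 links the two, and its overlaps with [Bi] are credited there.

Besides standard potential theory, we use three published facts.

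- **(F1)** A classical solution in $\mathbb R^n$ satisfies $|\nabla u|\le1$ [KW, Proposition A.5].
- **(F2)** For $n=2$, the function $W(R)=R^{-2}\int_{B_R}(|\nabla u|^2+\chi_\Omega)-R^{-3}\int_{\partial B_R}u^2$ satisfies $W'(R)=2R^{-2}\int_{\partial B_R}(u_r-u/R)^2$ [We].
- **(F3)** If $n=2$, $\Omega$ is connected and $\partial\Omega$ has finitely many components, then $\Omega$ is of type (1), (2) or (3) [Tr].

## 2. Symmetry in every dimension

In this section a *solution* is a positive multiple of a classical solution in $\mathbb R^n$. Thus $|\nabla u|$ equals a constant $Q>0$ on $\partial\Omega$.

### 2.1. Moving spheres

The Kelvin transform of $u$ in the sphere $\partial B_r(c)$ is
$$u_{c,r}(x)=\Big(\frac r{|x-c|}\Big)^{n-2}u\Big(c+r^2\frac{x-c}{|x-c|^2}\Big).$$
It is harmonic where it is positive.

**Lemma 2.1.** *Let $D$ be a bounded open set and $c\notin\overline D$. Suppose $u\ge u_{c,r}$ on $\partial D\cap B_r(c)$ for all $r\le r_1$. Then $u\ge u_{c,r}$ in $D\cap B_r(c)$ for all $r\le r_1$.*

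*Proof.* Take $c=0$ and write $u_r=u_{0,r}$. Suppose the conclusion fails, and let $r_*>0$ be the infimum of the radii at which it fails. By continuity it holds at $r_*$. Choose radii $r_j\downarrow r_*$ at which it fails.

The function $u_{r_j}-u$ has a positive maximum over the closure of $D\cap B_{r_j}$. It is attained only at interior points. The function is harmonic near every maximum point outside $\partial\Omega$, so by the strong maximum principle some maximum point $a_j$ lies on $\partial\Omega$. There
$$\nabla u_{r_j}(a_j)=\theta_j\nabla u(a_j),\qquad 0\le\theta_j\le1. \tag{2.1}$$
The inverse point $b_j=r_j^2a_j/|a_j|^2$ lies in $\Omega$. Put $\hat a_j=a_j/|a_j|$ and let $\mathcal R_j$ be the reflection in $\hat a_j^\perp$. Then
$$\nabla u_{r_j}(a_j)=\Big(\frac{|b_j|}{|a_j|}\Big)^{n/2}\Big(\mathcal R_j\nabla u(b_j)-(n-2)\frac{u(b_j)}{|b_j|}\hat a_j\Big). \tag{2.2}$$

Pass to limits $a_j\to a$ and $b_j\to b$. Since $u_{r_*}(a)\le u(a)=0$, we have $b\in\partial\Omega$. Now (2.1) and (2.2) give $(|b|/|a|)^{n/2}Q\le Q$. Hence $a=b$ and $\theta_j\to1$. It follows that $\nabla u(a)$ is fixed by the reflection in $a^\perp$, so the vector $a$ is tangent to $\partial\Omega$ at the point $a$.

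Let $d_j=|b_j-a_j|>0$. Both $u$ and $|\nabla u|$ are smooth up to $\partial\Omega$ near $a$ and constant on $\partial\Omega$. Also $(b_j-a_j)/d_j$ converges to a tangent vector. Therefore $u(b_j)=o(d_j)$ and $|\nabla u(b_j)|=Q+o(d_j)$. By (2.2),
$$|\nabla u_{r_j}(a_j)|\ge(1+d_j/|a_j|)\,(Q-o(d_j))>Q$$
for large $j$. This contradicts (2.1). ∎

### 2.2. A measure of asymmetry

Put $p=(n-2)/2$. A *test* is a quadruple $\tau=(m,\omega,h,\kappa)$ with $m\in\mathbb R^n$, $|\omega|=1$, $h>0$ and $0\le\kappa<1/h$. It *fails* if the number
$$[u](\tau)=(1-\kappa h)^p\,u(m+h\omega)-(1+\kappa h)^p\,u(m-h\omega)$$
is negative. A failing test still fails when $\kappa$ is increased.

If $\kappa>0$, the *sphere of the test* has centre $c=m+\omega/\kappa$ and radius $r=(\kappa^{-2}-h^2)^{1/2}$. Inversion in it exchanges the points $m\pm h\omega$. The test fails exactly when $u(a)<u_{c,r}(a)$ at $a=m+h\omega$. For a given sphere, every $a\in B_r(c)\setminus\{c\}$ arises from a test in this way.

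Fix $L=1/(100n)$. The letter $\ell$ denotes an affine function with $|\nabla\ell|=1$. A test is *$(R,\ell)$-admissible* if
$$|m|<R,\qquad h<L^2R,\qquad \kappa<1/R,\qquad \ell(m)<LR.$$
For such a test put
$$d_{R,\ell}(\tau)=\ell(m)/R-L|\omega-\nabla\ell|-LR\kappa .$$
Let $E(R,\ell)$ be the least $E\ge0$ such that, for both choices of sign, $d_{R,\pm\ell}\le E$ on all failing $(R,\pm\ell)$-admissible tests. Finally, set
$$E(R)=\min\{E(R,\ell):|\ell(0)|\le R/2\}\in[0,L].$$
The minimum exists because $E(R,\ell)$ is lower semicontinuous in $(u,\ell)$. The definition is invariant under multiplying $u$ by a positive constant, and under dilating space and $R$ together.

**Lemma 2.2.** *Let solutions $u_k$ converge to $|x_n|$ locally uniformly, and fix $R$.*

*(a) Let $\ell_k\to x_n$, and let $\tau_k$ be failing $(R,\ell_k)$-admissible tests for $u_k$ with $d_{R,\ell_k}(\tau_k)\ge0$. Then $\ell_k(m_k)\to0$. In particular, $E_k(R)\to0$.*

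*(b) If $\ell_k$ attains $E_k(R)$, then every limit of the $\ell_k$ is $\pm x_n$.*

*Proof.* Take $R=1$.

(a) Suppose that $\tau_k\to(m,\omega,h,\kappa)$ along a subsequence, with $0<m_n\le L$. From $d\ge0$ we get $\omega_n\ge\frac12$ and $\kappa\le m_n/L$.

If $h=0$, divide $[u_k](\tau_k)<0$ by $2h_k$. The convergence is $C^1$ near $m$, so $\omega_n\le p\kappa m_n\le pL$, which is false.

If $h>0$, then
$$(1-\kappa h)^p(m_n+h\omega_n)\le(1+\kappa h)^p|m_n-h\omega_n|.$$
For $s,t\in(0,L]$ we have $\log\frac{s+t}{|s-t|}\ge2st/L^2$. Hence $m_nh/L^2\le3p\kappa h\le3pm_nh/L$, which is also false.

(b) A limit $\ell$ has $E(1,\ell)=0$ for the function $|x_n|$. Suppose $\ell\ne\pm x_n$. Then there is $m\in B_1$ with $m_n\neq0$, $0<|\ell(m)|<L$ and $\ell(m)\,m_n\,\partial_n\ell\le0$. Choose the sign of $\ell$ so that $\ell(m)>0$. There are unit vectors $\omega$ arbitrarily close to $\nabla\ell$ with $m_n\omega_n<0$. For small $h$ the test $(m,\omega,h,0)$ then fails and has $d_{1,\ell}>0$, a contradiction. ∎

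**Proposition 2.3.** *There is $\rho=\rho(n)\in(0,\frac14)$ with the following property. If solutions $u_k$ converge to $|x_n|$ locally uniformly, then $E_k(\rho)\le\frac12E_k(1)$ for large $k$.*

*Proof.* We choose $\rho$ in Step 4, and we pass to subsequences freely. Suppose that $\varepsilon_k:=2E_k(\rho)>E_k(1)$. Then $0<\varepsilon_k\to0$.

By Lemma 2.2(b) we may change coordinates, by rigid motions tending to the identity, so that $x_n$ attains $E_k(1)$. The balls in the definition of admissibility are then centred at points tending to $0$. For either sign, every failing test with $|m|\le0.9$, $h<L^2$, $\kappa<1$ and $\pm m_n<L$ satisfies
$$\pm m_n\le\varepsilon_k+L|\omega\mp e_n|+L\kappa. \tag{2.3}$$

**Step 1: linearization.** On $\mathcal S=\{(x',y):|x'|<0.8,\ 0<y<L^2\}$ put
$$A_k(x',y)=\frac{u_k(x',-y)-u_k(x',y)}{2\varepsilon_k}.$$
On each compact subset of $\mathcal S$ these functions are harmonic for large $k$, and $\nabla u_k(x',\pm y)\to\pm e_n$. By (2.3), the tests $((x',\pm2\varepsilon_k),\pm e_n,y,0)$ do not fail. Hence $|A_k|\le2+o(1)$ locally uniformly. So $A_k\to A$, where $A$ is harmonic in $\mathcal S$ and $|A|\le2$.

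Let $\lambda_k\ge\varepsilon_k$ satisfy $\lambda_k\to0$ and $\varepsilon_k/\lambda_k\to\theta\in[0,1]$. We say that tests $\tau_k$ have *type* $(\xi,y,\mu,q,M)$ if
$$m_k'\to\xi,\quad h_k\to y,\quad \frac{(m_k)_n}{\lambda_k}\to\mu,\quad \frac{\omega_k-e_n}{\lambda_k}\to(-q,0),\quad\frac{\kappa_k}{\lambda_k}\to M.$$
If $(\xi,y)\in\mathcal S$, the convergence of the gradients and the relation $(\omega_k)_n=1+O(\lambda_k^2)$ give
$$\frac{[u_k](\tau_k)}{2\lambda_k}\longrightarrow\mu-pMy^2-\theta A(\xi,y). \tag{2.4}$$

**Step 2: a barrier.** *Let $\tau_k$ have type $(\xi,y,\mu,q,M)$, with $\kappa_k=\lambda_kM$, $|\xi|\le\frac14$ and $0\le y<y_0\le L^2/2$. Put*
$$\psi(x')=\mu+q\cdot(x'-\xi)+\tfrac M2|x'-\xi|^2 .$$
*Suppose that*
$$M\ge20(1+|\mu|+|q|),\qquad \psi(x')-\tfrac{n-1}2My_0^2>\theta A(x',y_0)\quad\text{for }|x'-\xi|\le\tfrac12. \tag{2.5}$$
*Then $\tau_k$ does not fail for large $k$.*

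Let $\partial B_{r_k}(c_k)$ be the sphere of $\tau_k$, and let $D=\{|x'-\xi|<\frac12,\ |x_n|<y_0\}$. For large $k$ we have $m_k+h_k\omega_k\in D$. So it suffices to check the hypothesis of Lemma 2.1.

Suppose it is violated at $a\in\partial D\cap B_r(c_k)$, with $r\le r_k$. Let $(m,\omega,h,\kappa)$ be the corresponding failing test; these objects depend on $k$. Since $c_k=m_k+\omega_k/(\lambda_kM)$,
$$0<h=\frac{r^2-|a-c_k|^2}{2|a-c_k|}\le a_n+o(1).$$
Thus $a$ is not on the bottom of $D$. From $\omega/\kappa=c_k-m$ we get
$$\kappa=\lambda_k(M+o(1)),\qquad|\omega-e_n|\le\lambda_k(|q|+M/2+o(1)).$$
The inequality $r\le r_k\le1/(\lambda_kM)$ gives
$$\omega_k\cdot(m-m_k)\ge\tfrac12\lambda_kM\big(|m-m_k|^2-h^2\big).$$
The bound (2.3) applies to this test as well. Together these yield
$$\psi(m')-\tfrac M2h^2-o(1)\ \le\ \frac{m_n}{\lambda_k}\ \le\ 1+L|q|+\tfrac32LM+o(1). \tag{2.6}$$

If $a$ is on the side of $D$, then $|m'-\xi|\to\frac12$. Now (2.6) gives $(\frac18-2L)M\le1+|\mu|+|q|$, contrary to (2.5).

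If $a$ is on the top of $D$, then $h\to y_0$, because $m_n\to0$ by (2.6). Let $m'\to x'$. Since the tests fail, (2.4) and (2.6) give
$$\psi(x')-(\tfrac12+p)My_0^2\le\theta A(x',y_0).$$
This also contradicts (2.5).

**Step 3: the even extension of $A$ is harmonic in $\{|x'|<\frac14,\ |y|<L^2\}$.** Take $\lambda_k=\varepsilon_k$, so that $\theta=1$. By Step 2 and (2.4), condition (2.5) implies $A(\xi,y)\le\mu$ for all $0<y<y_0$.

Let $\bar A$ be the upper semicontinuous envelope of $A(x',|y|)$, and let $\gamma>0$. Suppose a $C^2$ function touches $\bar A+\gamma|y|$ from above at $(\xi_0,0)$, with $|\xi_0|<\frac14$. We may take this function even in $y$. Since $A$ is bounded, there are $q$ and $C$ such that, throughout $\mathcal S$,
$$A(x',y)\le\bar A(\xi_0,0)+q\cdot(x'-\xi_0)+C(|x'-\xi_0|^2+y^2)-\gamma y .$$
Take $M=\max\{2C,20(4+|q|)\}$, then $y_0$ small, and $\mu=\bar A(\xi_0,0)-\gamma y_0/2$. Then (2.5) holds for $\xi=\xi_0$, and hence for all nearby $\xi$. So $\bar A(\xi_0,0)\le\mu$, which is false.

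Thus $\bar A+\gamma|y|$ is subharmonic in the viscosity sense, and hence subharmonic. Letting $\gamma\to0$ gives $\Delta\bar A\ge0$ in distributions. The reflection $x_n\mapsto-x_n$ preserves (2.3) and replaces $A$ by $-A$. This gives the opposite inequality and proves the claim.

By interior estimates and evenness, there are an affine function $P(x')$ and a constant $C_0=C_0(n)$ with
$$|P(0)|+|\nabla P|\le C_0,\qquad|A(x',y)-P(x')|\le C_0(|x'|^2+y^2)\quad\text{in }\mathcal S.$$

**Step 4: improvement.** Let
$$\ell_k=\frac{x_n-\varepsilon_kP(x')}{(1+\varepsilon_k^2|\nabla P|^2)^{1/2}}.$$
For large $k$ we have $E_k(\rho,\ell_k)\ge E_k(\rho)=\varepsilon_k/2$. After reflecting in $x_n$ if necessary, there are failing $(\rho,\ell_k)$-admissible tests $\tau_k$ with $d_{\rho,\ell_k}(\tau_k)\ge\varepsilon_k/4$.

Put $\lambda_k=4\ell_k(m_k)/\rho$. Then $\lambda_k\ge\varepsilon_k$, and $\lambda_k\to0$ by Lemma 2.2(a). Also $L|\omega_k-\nabla\ell_k|+L\rho\kappa_k\le\lambda_k/4$. So the tests have a type $(\xi,y,\mu,q,M')$ with
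$$|\xi|\le\rho,\quad y\le L^2\rho,\quad\mu=\theta P(\xi)+\frac\rho4,\quad|q-\theta\nabla P|\le\frac1{4L},\quad M'\le\frac1{4L\rho}.$$

Set $M=1/(4L^3\rho)$ and $y_0=2L^2\rho$. Increase $\kappa_k$ to $\lambda_kM$; the tests still fail. If $\rho$ is small in terms of $n$, then $M\ge20(1+|\mu|+|q|)$ and $M\ge8C_0$. With $t=|x'-\xi|$ we then have
$$\begin{aligned}\psi(x')-\tfrac{n-1}2My_0^2-\theta A(x',y_0)&\ge\frac\rho4-\frac t{4L}+\frac M2t^2-\frac{n-1}2L\rho-C_0(2t^2+3\rho^2)\\&\ge\rho\Big(\frac14-\frac{nL}2-3C_0\rho\Big).\end{aligned}$$
This is positive for small $\rho=\rho(n)$. So (2.5) holds, and Step 2 gives a contradiction. ∎

### 2.3. Proof of Theorem 2

By the hypothesis and Proposition 2.3, $E(\rho R)\le\frac12E(R)$ for all large $R$. For such $R$ and every $j$,
$$E(R)\le2^{-j}E(\rho^{-j}R)\le2^{-j}L.$$
Hence $E(R)=0$.

Choose $R_k\to\infty$ with $u(R_kx)/N_k\to|x\cdot e|$, and let $\ell_k$ attain $E(R_k)=0$. By Lemma 2.2(b) we may assume $\nabla\ell_k\to e$ and $\ell_k(0)=o(R_k)$. The tests with $\kappa=0$ and $\omega=\pm\nabla\ell_k$ give
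$$u(m\pm h\nabla\ell_k)\ge u(m\mp h\nabla\ell_k)$$
whenever $|m|<R_k$, $0<h<L^2R_k$ and $0<\pm\ell_k(m)<LR_k$.

If $\ell_k(0)$ were unbounded, $u$ would be monotone in the direction $e$ on all of $\mathbb R^n$. The same would then hold for $|x\cdot e|$, which is absurd. So a subsequence of the $\ell_k$ converges to some $\ell$. In the limit, $u(m\pm he)\ge u(m\mp he)$ whenever $\pm\ell(m)\ge0$ and $h>0$. This is the stated symmetry and monotonicity. ∎

## 3. Planar solutions at infinity

In Sections 3 and 4, $u$ is a classical solution in $\mathbb R^2=\mathbb C$, the set $\Omega$ is connected, and $\partial\Omega$ has infinitely many components. In this section we prove that $u$ is asymptotic to a wedge.

Put $K=\{u=0\}$ and call its components *holes*. Let $g=u_x-iu_y$ in $\Omega$ and $g=0$ in $K$. The holomorphic function $g|_\Omega$ is not constant, so $|g|<1$ in $\Omega$ by (F1). Hopf's lemma for $\log|g|$ then shows that every hole is strictly convex (see [Tr, §2]). In particular, there are infinitely many holes.

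The measure $\mu=\Delta u$ is arclength on $\partial\Omega$, and $\mu(B_R)\le2\pi R$ by (F1). The inner unit normal of $\Omega$ is $\bar g$, so in distributions
$$\bar\partial(g^2)=\partial\chi_\Omega. \tag{3.1}$$

We use two facts about locally bounded subharmonic functions. First, a locally uniformly bounded sequence of them has a subsequence converging in $W^{1,1}_{\rm loc}$.

Second, let $v$ be such a function and let $B$ be a disk. The measure $\nu=\Delta v$ has locally finite logarithmic energy, and in particular no atoms. In $B$ write
$$2\partial v=g_0+\frac1{2\pi}\int_B\frac{d\nu(\zeta)}{z-\zeta},$$
with $g_0$ holomorphic. For $\phi\in C_c^\infty(B)$, partial fractions and Fubini's theorem give
$$-\int(2\partial v)^2\,\bar\partial\phi=\int g_0\phi\,d\nu+\frac1{4\pi}\iint_{B\times B}\frac{\phi(z)-\phi(\zeta)}{z-\zeta}\,d\nu\,d\nu=:I_v(\phi). \tag{3.2}$$
If $v$ is a multiple of a classical solution, with boundary gradient $Q$, then (3.1) says
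$$I_v(\phi)=Q^2\int_{\{v=0\}}\partial\phi. \tag{3.3}$$

Place the origin on $\partial\Omega$ and set
$$V(R)=|K\cap B_R|,\qquad N(R)^2=\frac1{2\pi R}\int_{\partial B_R}u^2,\qquad u_R(z)=\frac{u(Rz)}{N(R)}.$$

**Lemma 3.1.** *As $R\to\infty$, we have $V(R)=o(N(R)^2)$ and $\int_{B_R}|\nabla u|^2\le(2\pi+o(1))N(R)^2$. Also $0\le RN'/N\le1+o(1)$.*

*Proof.* Along a subsequence of any sequence $R\to\infty$, the functions $u(Rz)/R$ converge to some $v$, locally uniformly and in $H^1_{\rm loc}$. By the perimeter bound, we may assume that $\chi_{\Omega/R}$ converges in $L^1_{\rm loc}$ to a characteristic function $\chi$.

By (F2), $v$ is homogeneous of degree one. It is harmonic where it is positive, so $v=s_1y^++s_2y^-$ after a rotation. Hence $W(\infty)=\int_{B_1}\chi$. We have $\chi=1$ where $v>0$. By (3.1), $\chi$ is constant on a half-plane where $v=0$. So $W(\infty)\in\{0,\frac\pi2,\pi\}$.

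But $W(0+)=\frac\pi2$, and $W$ is not constant because $u$ is not homogeneous. Therefore $W(\infty)=\pi$ and $V(R)=o(R^2)$. The inequality $W\le\pi$ reads
$$\pi R\,(N^2)'=\int_{B_R}|\nabla u|^2\le2\pi N^2+V. \tag{3.4}$$

Fix a small $\delta>0$. Cover $B_R$ by disks $B^i$ of radius $\delta R$, centred in $B_R$, with bounded overlap. For large $R$, the set $K$ fills less than half of each. Since $u\ge0$ is subharmonic, Jensen's formula gives
$$\mu(B^i)\le\frac{CN(4R)}{\log(1/\delta)},\qquad\mu(B_{2R})\le CN(4R).$$
The relative isoperimetric inequality yields $V(R)\le C\sum_i\mu(B^i)^2\le CN(4R)^2/\log(1/\delta)$. Thus $V(R)=o(N(4R)^2)$.

Integrating (3.4) now gives $N(2R)^2\le4N(R)^2+o(1)N(8R)^2$. Let $S(R)=\sup_{r\ge R}N(r)^2/r^4$, which is finite by (F1). For large $R$ and $r\ge2R$, the last inequality gives $N(r)^2/r^4\le\frac12S(R)$. So the supremum is attained in $[R,2R]$, and $S(R)\le N(2R)^2/R^4$. In particular, $N(8R)\le64N(2R)$. Hence $V=o(N^2)$, and (3.4) gives the other claims. ∎

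The next lemma uses Delort's method [De] for passing to the limit in (3.2). The same dichotomy appears for minimal surfaces in [Bi].

**Lemma 3.2.** *One of the following holds for the subsequential limits of $u_R$ as $R\to\infty$:*

*(I) every limit is the constant $1$;*

*(II) every limit is $\sqrt2\,|z\cdot e|$ for some unit vector $e$.*

*Proof.* By Lemma 3.1, the $u_R$ are bounded in $L^\infty_{\rm loc}$ and in $H^1_{\rm loc}$. Let $v\ge0$ be a limit, and define $N_v$ in the same way as $N$. By compactness of traces, $N_v(1)=1$. Lemma 3.1 also gives $\int_{B_r}|\nabla v|^2\le2\pi r^2$ for $r\ge1$.

For $u_R$ we have $Q=R/N(R)$, so the right side of (3.3) tends to zero. Choose $B$ with $\Delta v(\partial B)=0$. The kernel in (3.2) is bounded, and it is continuous off the diagonal. The diagonal is null for $\Delta v\otimes\Delta v$. The holomorphic parts $g_0$ converge locally uniformly in $B$. Hence $I_v(\phi)=\lim I_{u_R}(\phi)=0$.

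So $(\partial v)^2$ is entire, and the energy bound makes it constant. Thus $v$ is a nonnegative convex function of one variable whose slope has constant modulus:
$$v=c+a|z\cdot e-b|,\qquad a,c\ge0.$$
From $N_v(1)=1$ we get $a\le\sqrt2$, with equality only if $b=c=0$. If $a<\sqrt2$, then $N_v(r)/r$ is strictly decreasing. The corresponding limit of $u_{2R}$ has slope $a'=2a/N_v(2)$. So $a'>a$ whenever $0<a<\sqrt2$.

Let $a_j$ be the mean of $|\nabla u_{2^j}|$ over $B_1$. Every limit point of $(a_j,a_{j+1})$ is a pair $(a,a')$ as above. So either $a'>a$, or $a=a'\in\{0,\sqrt2\}$. The sequence $a_j$ therefore crosses each level in $(0,\sqrt2)$ downwards only finitely often. Hence it converges, and its limit is $0$ or $\sqrt2$. Every large $R$ is within a factor $2$ of some $2^j$, so the lemma follows. ∎

**Lemma 3.3.** *Alternative (I) does not occur.*

*Proof.* This separating line argument is taken from [Bi]. In case (I), $N(2R)/N(R)\to1$. Hence $N(R)+\mu(B_R)=O(R^{1/4})$, and all holes are bounded. The entire function
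$$g(z)-\frac1{2\pi}\int_{\mathbb C}\frac{d\mu(\zeta)}{z-\zeta}$$
vanishes, because its mean modulus over $B_R$ tends to zero. So (3.2) and (3.3) hold for $u$ with $B=\mathbb C$ and $g_0=0$.

Choose $z_1\in\partial\Omega$ with $R=|z_1|$ large. Consider the lines $\{z\cdot e=t\}$ with $|e-z_1/R|<\frac12$ and $0<t<R/2$. They separate $0$ from $z_1$, and their parameters $(e,t)$ form a set of measure at least $R/2$. The parameters of the lines that meet $\partial\Omega$ have measure at most
$$\int_{S^1}\mu(\{|z\cdot e|\le R\})\,de\le C\int\min\{1,R/|z|\}\,d\mu=O(R^{1/4}).$$
So some line misses $K$ and has holes on both sides. Choose coordinates in which it is $\{\operatorname{Re}z=0\}$.

Let $\phi_r\ge0$ be a standard cutoff, equal to $1$ on $B_r$ and supported in $B_{2r}$. Use (3.3) with a test function that agrees with $\phi_r\chi_{\{\operatorname{Re}z>0\}}$ near $K$. The right side is $O(V(2r)/r)=O(r^{-1/2})$. The pairs $z,\zeta$ on the same side of the line also contribute $O(r^{-1/2})$. Taking real parts,
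$$\iint_{\operatorname{Re}z>0>\operatorname{Re}\zeta}\phi_r(z)\,\frac{\operatorname{Re}(z-\zeta)}{|z-\zeta|^2}\,d\mu\,d\mu=O(r^{-1/2}).$$
For large $r$ the left side is bounded below by a positive constant, a contradiction. ∎

**Proposition 3.4.** *The solution $u$ is asymptotic to a wedge.*

*Proof.* Let $v_k=u_{R_k}\to\sqrt2|y|$ in $W^{1,1}_{\rm loc}$, and put $\nu_k=\Delta v_k$. We must show that the convergence is locally uniform.

Let $B=B_{2\delta}(z_0)$ have closure disjoint from $\{y=0\}$. Then $\sigma_k=\nu_k(B)\to0$. We claim that $\nu_k(B_\delta(z_0))=0$ for large $k$.

Otherwise there are free boundary points $z_k\in B_\delta(z_0)$ of $v_k$. For each $k$ we have $\nu_k(B_r(z_k))/r^2\to\infty$ as $r\to0$. So there is a largest $r_k>0$ with $\nu_k(B\cap\overline B_{r_k}(z_k))\ge r_k^2$. It satisfies $r_k^2\le\sigma_k$, and
$$\nu_k(B\cap B_r(z_k))\le\min\{r^2,\sigma_k\}\quad\text{for }r>r_k.$$

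Apply (3.3) with a standard cutoff $\phi$ between $B_{r_k}(z_k)$ and $B_{2r_k}(z_k)$. The functions $g_0$ converge locally uniformly in $B$ to a constant of modulus $\sqrt2$. So the first term of $I_{v_k}(\phi)$ has modulus at least $r_k^2$. The double integral is at most
$$Cr_k^3+Cr_k^2\int_0^\infty\frac{\min\{r^2,\sigma_k\}}{r^2}\,dr=o(r_k^2).$$
Since $\int\partial\phi=0$, the relative isoperimetric inequality bounds the right side of (3.3) by $C\nu_k(B_{2r_k}(z_k))^2/r_k\le Cr_k^3$. This contradiction proves the claim.

Thus, on compact subsets of $\{y\ne0\}$, the $v_k$ are eventually harmonic and converge uniformly. Near $\{y=0\}$, uniform convergence follows from $v_k\ge0$ and the sub-mean value inequality. ∎

## 4. Symmetric planar solutions are periodic

By Proposition 3.4 and Theorem 2, we may assume that $u(x,-y)=u(x,y)$ and that $u_y\ge0$ for $y>0$. Every hole then meets the $x$-axis and is symmetric about it. The holes are strictly convex and locally finite in number. Therefore
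$$\Omega^+=\Omega\cap\{y>0\}=\{y>f(x)\}$$
for a continuous function $f\ge0$. The boundary of $\Omega^+$ consists of segments of the axis, which we call *gaps*, alternating with upper boundaries of holes, which we call *arcs*. There are infinitely many holes, so there are bounded gaps and bounded arcs.

### 4.1. Coordinates

We use the Weierstrass data of [Tr]; compare also [Bi]. The holomorphic function $G=u_y+iu_x$ maps $\Omega^+$ into the right half of the unit disk. Write
$$G=\tan(\vartheta/2),\qquad0<\operatorname{Re}\vartheta<\pi/2.$$
Define $w=\xi+i\eta$ by $dw=\frac12(1+G^2)\,dz$.

On a gap, $G$ is imaginary, so $dw$ is real. On an arc, $|G|=1$ and $G\,dz$ is real, so $G^2dz=d\bar z$ and $dw=dx$. We may therefore normalize $\eta=0$ on $\partial\Omega^+$. Since $\eta_y>0$, the function $\eta$ is positive in $\Omega^+$.

Compose $\eta$ with a Riemann map from the upper half-plane $\mathbb H$ onto $\Omega^+$ that fixes $\infty$. The result is positive, harmonic and zero on $\mathbb R$, so it is a multiple of the imaginary part. Hence $w$ maps $\Omega^+$ conformally onto $\mathbb H$, and it is a homeomorphism between the closures.

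From now on we regard $u$, $v:=y-\eta$ and $\vartheta$ as functions of $w$. For a harmonic function $F$, put $DF=F_\eta+iF_\xi$, which is holomorphic. Then
$$Du=\sin\vartheta,\qquad Dv=\cos\vartheta,\qquad dz=(1+\cos\vartheta)\,dw. \tag{4.1}$$
In particular, $u_\eta>0$ and $v_\eta>0$. Gaps and arcs are now alternating open intervals of $\mathbb R$, with the following properties.

- On gaps, $u>0=v$ and $\operatorname{Re}\vartheta=0$.
- On arcs, $v>0=u$ and $\operatorname{Re}\vartheta=\pi/2$.
- The function $\vartheta$ extends analytically across each gap and arc.
- At successive endpoints, $G$ equals $i$ and $-i$ alternately. So $\operatorname{Im}\vartheta$ tends alternately to $+\infty$ and $-\infty$.

A *centre* is a point of a gap or arc at which $\vartheta$ is real. Each bounded gap or arc contains one. This description is unchanged if we exchange $u$ with $v$, gaps with arcs, and $\vartheta$ with $\pi/2-\vartheta$. We call this exchange *duality*.

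By the Herglotz representation,
$$u=\alpha\eta+u_0,\qquad v=\beta\eta+v_0,$$
where $\alpha,\beta\ge0$, and $u_0,v_0$ are positive harmonic functions that are $o(\eta)$ on the imaginary axis. Every nonnegative harmonic function on $\mathbb H$ satisfies
$$|DF|\le F/\eta. \tag{4.2}$$
So $\sin\vartheta\to\alpha$ and $\cos\vartheta\to\beta$ along the imaginary axis, and $\alpha^2+\beta^2=1$. Hopf's lemma for $u_0$ at the centre of an arc gives $1-\alpha>0$. By duality, $1-\beta>0$. Hence $0<\alpha,\beta<1$.

Put $c=\alpha u_0+\beta v_0$. From (4.1) we obtain the key identity
$$Dc=-\tfrac12\big((Du_0)^2+(Dv_0)^2\big). \tag{4.3}$$

### 4.2. Uniform bounds

**Lemma 4.1.** *The functions $u_0$ and $v_0$ are bounded and uniformly continuous on $\overline{\mathbb H}$. The lengths of the gaps and arcs are bounded.*

*Proof.* By (4.2) and (4.3), $|\nabla(1/c)|\le C/\eta^2$. So $1/c$ has the same limit $l$ along every vertical line, and $|1/c-l|\le C/\eta$. If $l=0$, then $c\ge\eta/C$, which is false. Hence $c$ is bounded on some half-plane $\{\eta\ge\eta_1\}$. Since $u$ and $v$ increase with $\eta$, both $u_0$ and $v_0$ are bounded on $\mathbb H$.

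By (4.2), $\operatorname{Im}\vartheta$ is bounded on $\{\eta\ge1\}$. The Schwarz–Pick lemma for $e^{2i\vartheta}:\mathbb H\to\mathbb H$ gives $|\vartheta'|\le1/(2\eta)$. Hence $|Du|+|Dv|\le C\eta^{-1/2}$ for $\eta\le1$. This gives uniform Hölder continuity.

On a gap, $v_0=0$ and $\partial_\eta v_0=\cosh(\operatorname{Im}\vartheta)-\beta\ge1-\beta$. If the gap contains an interval of length $2r$, odd reflection and the interior gradient estimate give $1-\beta\le C/r$. The bound for arcs follows by duality. ∎

We record a consequence. Suppose $\xi_j\in\mathbb R$ and $\liminf u(\xi_j)>0$. Then an interval $(\xi_j-r,\xi_j+r)$ of fixed length lies in a gap. The functions $\vartheta(\xi_j+\cdot)$ extend by reflection to $\mathbb H\cup B_r$. They have bounded real parts and are bounded at $i$. So, along a subsequence:

**(C)** The translates of $\vartheta$ converge locally uniformly in $\mathbb H\cup B_r$, and the translates of $u_0$ and $v_0$ converge locally uniformly in $\overline{\mathbb H}$.

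### 4.3. The comparison argument

On the closed strip $0\le\operatorname{Re}\vartheta\le\pi/2$ define
$$\hat u(\vartheta)=\operatorname{Re}\int_\vartheta^{\pi/2}\frac{d\zeta}{\sin\zeta+\alpha},\qquad\hat v(\vartheta)=\operatorname{Re}\int_0^\vartheta\frac{d\zeta}{\cos\zeta+\beta}.$$
The function $\hat u$ vanishes on $\operatorname{Re}\vartheta=\pi/2$, and $\hat v$ vanishes on $\operatorname{Re}\vartheta=0$. Both integrands have positive real part. Integrating horizontally, we see that $\hat u$ and $\hat v$ are smooth, bounded and nonnegative, and tend to zero as $|\operatorname{Im}\vartheta|\to\infty$. Also $\hat u(0)>0$ and $\hat v(\pi/2)>0$.

Let $T$ be the least number such that
$$u\le T\hat u(0)\ \text{ at all centres of gaps},\qquad v\le T\hat v(\pi/2)\ \text{ at all centres of arcs}.$$
By Lemma 4.1, $0<T<\infty$. Set
$$Y=T\,\hat u\circ\vartheta-u_0,\qquad Z=T\,\hat v\circ\vartheta-v_0.$$
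These functions are bounded, harmonic and continuous on $\overline{\mathbb H}$. The function $Y$ vanishes on the closed arcs, and $Z$ vanishes on the closed gaps. Differentiation gives
$$DY=J\,(\sin\vartheta-\alpha),\qquad DZ=J\,(\cos\vartheta-\beta),\qquad J=\frac{-iT\vartheta'}{\sin^2\vartheta-\alpha^2}-1. \tag{4.4}$$
The meromorphic function $J$ is finite and real on gaps and arcs. In situation (C), the translates of $Y$ and $Z$ converge in $C^1$ on compact subsets of $\mathbb H\cup(-r,r)$.

**Proposition 4.2.** $J\equiv0$.

*Proof.* **Step 1: $Y\ge0$ and $Z\ge0$.** By duality it suffices to treat $Y$. Suppose $\inf Y=-\delta<0$. Since $Y$ is bounded, this is also its infimum over $\mathbb R$. So there are points $\xi_j$, each minimizing $Y$ over a gap, with $0>Y(\xi_j)\to-\delta$.

By the choice of $T$, the point $\xi_j$ is not a centre. Thus $\vartheta(\xi_j)=it$ with $t\ne0$. At this point $0=Y_\xi=J\sinh t$. Hence $J(\xi_j)=0$, and so $\nabla Y(\xi_j)=0$.

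Since $u(\xi_j)\ge-Y(\xi_j)$, we may apply (C). The limit of the translates of $Y$ attains its minimum $-\delta$ at $0$, with zero gradient. By Hopf's lemma it is constant. As $\hat u\ge0$, the limit of the translates of $u_0$ is then at least $\delta$ on $\overline{\mathbb H}$. But $u_0$ vanishes at the endpoints of the gap containing $\xi_j$, and these lie at bounded distance from $\xi_j$. This is a contradiction.

**Step 2: $H:=\alpha Y+\beta Z$ has infimum zero on the line $\eta=1$.** By the choice of $T$ and duality, we may assume that there are centres $\xi_j$ of gaps with $Y(\xi_j)\to0$. Then $u(\xi_j)\to T\hat u(0)>0$, so (C) applies.

Consider $F=(1-\beta)Y+\alpha Z\ge0$. We have $F(\xi_j)\to0$. Since $\vartheta(\xi_j)=0$, equation (4.4) gives
$$DF(\xi_j)=J(\xi_j)\big(-(1-\beta)\alpha+\alpha(1-\beta)\big)=0.$$
By Hopf's lemma, the limit of the translates of $F$ vanishes identically. Hence $H(\xi_j+i)\to0$.

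**Step 3.** By (4.3) and (4.4),
$$DH=J\,Dc=-\tfrac12\,(Du_0\,DY+Dv_0\,DZ).$$
Apply (4.2) to the four nonnegative functions $u_0,v_0,Y,Z$. Since $u_0$ and $v_0$ are bounded, we get $|\nabla H|\le CH/\eta^2$.

Suppose $H>0$. Then $|\nabla\log H|\le C/\eta^2$. So $\log H$ has the same finite limit along every vertical line, and on $\eta=1$ it differs from that limit by at most $C$. This contradicts Step 2. Therefore $H\equiv0$. It follows that $Y\equiv0$, and hence $J\equiv0$. ∎

### 4.4. Proof of Theorem 1

Suppose first that $\Omega$ is connected. By (F3), we may assume that $\partial\Omega$ has infinitely many components. Proposition 4.2 then gives
$$dw=\frac{-iT\,d\vartheta}{\sin^2\vartheta-\alpha^2}.$$
Rescale the solution so that $T=\alpha$. By Lemma 4.1, all gaps and arcs are bounded, so they form a doubly infinite sequence.

On an arc, $\vartheta=\pi/2+it$ with $t$ ranging over $\mathbb R$. By (4.1),
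$$dz=\frac{\alpha(1-i\sinh t)}{\cosh^2t-\alpha^2}\,dt .$$
Since $y=0$ at the endpoints, integration gives
$$x=x_0+\frac1\beta\arctan\Big(\frac\alpha\beta\tanh t\Big),\qquad y=\operatorname{artanh}\frac\alpha{\cosh t}.$$
Eliminating $t$ gives $\cos\beta(x-x_0)=\beta\cosh y$. So every hole is a translate of $K_\beta$, and its width is $\frac2\beta\arctan\frac\alpha\beta$.

On a gap, $\vartheta=it$. The length of the gap in the $z$-plane is therefore
$$\int_{\mathbb R}\frac{\alpha(1+\cosh t)}{\sinh^2t+\alpha^2}\,dt=\pi+\frac2\beta\arctan\frac\beta\alpha .$$
Adding the width of a hole, we find that consecutive holes differ by the translation $\pi+\pi/\beta$. Thus $\Omega$ is of type (4).

The slope at infinity is $\alpha/(1+\beta)=\sqrt{(1-\beta)/(1+\beta)}$. The solutions of [BSS] realize every slope in $(0,1)$ (see [Tr], [BK2]), so every $\beta\in(0,1)$ occurs.

Finally, suppose $\Omega$ is disconnected. The restriction of $u$ to each component, extended by zero, is a classical solution. So each component is on the list. Every domain on the list has positive area density at infinity, and types (2)–(4) have density one. Hence all components are half-planes. There are then exactly two, and $\Omega$ is the complement of a strip. ∎
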